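\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\MRV}{\mathrm{MRV}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}{Fact}

\begin{document}

\title{Classification of Rauzy--Veech groups of quadratic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the plus and minus Rauzy--Veech groups of every connected component of every stratum of quadratic differentials with at most simple poles. They are all arithmetic, and so is the group acting on the whole homology of the orientation double cover. We determine the latter for every non-hyperelliptic component outside four strata of genus two and three.
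\end{abstract}

\maketitle

\section{Introduction}

Zorich conjectured that the Rauzy--Veech groups of Abelian differentials are Zariski-dense \cite{Z1}. Avila, Matheus and Yoccoz proved this for hyperelliptic components \cite{AMY}. Guti\'errez-Romo proved it in general, by computing the groups and finding that they have finite index \cite{G1}. His computation has since been extended to relative homology \cite{CS2,ACMSS} and, in genus at least five, to the mapping class group \cite{CS1}.

Less is known for quadratic differentials. Let $(X,\xi)$ be a quadratic differential with at most simple poles which is not the square of an Abelian differential, and let $\hat X$ be its orientation double cover, with involution $\tau$. The Rauzy--Veech group $\RV$ acts on $V=H_1(\hat X;\Z)$. Its actions on the plus and minus lattices $V^\pm$ are the groups $\RV^\pm$. Guti\'errez-Romo showed that $\RV^+$ has finite index if there are at least three singularities, not all even, and that $\RV^-$ does if moreover exactly two are odd \cite{G2}. For general components, Bell, Delecroix, Gadre, Guti\'errez-Romo and Schleimer proved that $\RV^+$ and $\RV^-$ are Zariski-dense \cite{BDGGS}. This leaves finite index open for the minimal strata $\Q(4g-4)$, among others.

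We extend the classification of \cite{G1} to all of these components. Below, $\eps$ is the holonomy class of $\xi$, and $\rho$ is a $\Z/4$-valued function on $H_1(X;\Z)$ given by winding numbers. Strata of genus zero count as non-hyperelliptic.

\begin{thm}\label{thm:main}
For every connected component of every stratum of quadratic differentials, $\RV^+$ and $\RV^-$ are explicit finite-index subgroups of $\Sp(V^+)$ and $\Sp(V^-)$. For a non-hyperelliptic component of genus $g$ they are as follows.
\begin{enumerate}
\item[(I)] If some singularity has odd order, then $\RV^+=\Sp(2g,\Z)$. The group $\RV^-$ consists of all elements of $\Sp(V^-)$ whose action on the discriminant group is induced by a permutation of the odd singularities preserving their orders and the root.
\item[(II)] If all orders are even and some order is $2$ modulo $4$, then $\RV^+$ is the stabilizer of $\eps$ in $\Sp(2g,\Z)$, and $\RV^-=\Sp(2g-2,\Z)$.
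\item[(III)] If all orders are divisible by $4$, then $\RV^-=\Sp(2g-2,\Z)$, and $\RV^+$ is the stabilizer of $\rho$ in $\Sp(2g,\Z)$. The only exception is $\Q(8)$, where $\RV^+$ has index two in this stabilizer.
\end{enumerate}
\end{thm}

The hyperelliptic groups are given in Proposition \ref{prop:hyp}. We call I, II or III the \emph{type} of a stratum.

We also find how the two groups are tied together. Let $U$ be $V^+$ in type I and $V^-$ otherwise. This lattice is unimodular. Let $N\subseteq\Sp(U)$ be the group of elements of $\RV$ acting trivially on the other lattice. Let $N_2\subseteq\Sp(U)$ be the level-two subgroup and $N_1$ Igusa's subgroup of level $(2,4)$. A subgroup $N_0$ of index two in $N_1$ is defined in Section \ref{sec:transvections}.

\begin{thm}\label{thm:joint}
For every component, $\RV$ has finite index in the centralizer of $\tau$ in $\Sp(V)$. Suppose that the component is non-hyperelliptic, has positive genus, and is not $\Q(5,-1)$, $\Q(4,1,-1)$, $\Q(8)$ or $\Q(4,4)$. Then:
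\begin{itemize}
\item $N=N_2$ if some order is odd and some order is $2$ modulo $4$;
\item $N=N_0$ if all orders are divisible by $8$;
\item $N=N_1$ in all other cases.
\end{itemize}
\end{thm}

This determines $\RV$; see Theorem \ref{thm:classification}. For the four excluded strata and the hyperelliptic components we know $\RV^\pm$ exactly and that $N$ has finite index, but we do not compute $N$.

\begin{cor}\label{cor:monodromy}
The monodromy group of every component, acting on $H_1(\hat X;\Z)$, is arithmetic. For non-hyperelliptic components, both theorems hold for it once the root is ignored.
\end{cor}

As in \cite{G1}, we first obtain a level-two subgroup and then work modulo two. Explicit permutations are replaced by a triple of cylinders present in every one-cylinder surface, and by Janssen's theory of vanishing lattices \cite{Ja}. One-cylinder surfaces were used to study components in \cite{KZ,La,Z2}. Baraglia applied Janssen's theory to Prym lattices in the Hitchin fibration \cite{Ba}. Our argument in genus one uses the Abel--Jacobi map, as Walker did \cite{Wa}.

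Section \ref{sec:prelim} sets up the lattices and their invariants. In Section \ref{sec:level} we show that cylinder twists generate level-two subgroups, and in Section \ref{sec:degenerations} we obtain further elements from degenerations. Theorems \ref{thm:main} and \ref{thm:joint} are proved in Sections \ref{sec:plusminus} and \ref{sec:joint}. The Appendix treats $\Q(8)$.

\section{Rauzy--Veech groups}\label{sec:prelim}

\subsection{Rauzy--Veech groups and monodromy}
Fix a component $\Q$ and a point $(X,\xi)\in\Q$ of genus $g$. Let $Z$ be the set of zeros and poles, let $2m$ be the number of those of odd order, and put $X_\circ=X\setminus Z$. There are no marked regular points.

Rauzy induction uses a \emph{root}, that is, a horizontal prong at a singularity $z_0$. We use the unlabelled Rauzy diagram of \cite{BDGGS}. By that paper, its fundamental group surjects onto that of the component of rooted differentials. The loop $e^{it}\xi$ moves the root to the next prong and has trivial monodromy. Hence the modular Rauzy--Veech group $\MRV\subseteq\Mod(X,Z)$ is the stabilizer of $z_0$ in the monodromy group of $\Q$.

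We let $\RV$ be the group induced on $V$ by all lifts of elements of $\MRV$ to $\hat X$. In particular, $\tau\in\RV$ by convention. Labelled diagrams, as in \cite{G2}, give finite-index subgroups, so our finite-index statements apply to them too.

\subsection{The homology of the double cover}
Let $p\colon\hat X\to X$ be the cover, and let $\eps\in H^1(X_\circ;\Z/2)$ be its class. For $x\in V$ put $x^+=p_*x$ and $x^-=x-\tau x$. These vectors form the lattices $V^\pm$, with alternating forms
\[
x^\pm\cdot y^\pm=x\cdot y\pm x\cdot\tau y .
\]
Put $(U,\Lambda)=(V^+,V^-)$ and $h=g$ if $m\ge1$. Put $(U,\Lambda)=(V^-,V^+)$ and $h=g-1$ if $m=0$.

We can cut $X$ into two pieces, the first having genus $h$ and trivial cover. If $m\ge1$, the second is a disc containing the odd singularities. If $m\geq 2$, it may be chosen to contain any given arc joining two of them. If $m=0$, the second piece is a one-holed torus, which may be chosen to contain any given simple closed curve with $\eps=1$. Accordingly,
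\[
V=\Z[\tau]^{2h}\perp V_0,\qquad \Lambda=U\perp\Lambda_0 .
\]
Here $U$ is unimodular of rank $2h$, and $\Lambda_0$ is the unimodular lattice $V_0$ with its form doubled. Let $a_i,b_i$ be a symplectic basis of $U$. Lifting curves in the first piece to one sheet, and identifying $\Lambda_0$ with $V_0$, gives a linear section $\lambda\mapsto\tilde\lambda$ of $V\to\Lambda$.

Put $M=U/2U$. Then $M$ is also the quotient of $\Lambda/2\Lambda$ by its radical, and $V$ is the set of pairs $(u,\lambda)\in U\times\Lambda$ with the same image in $M$. So the centralizer of $\tau$ consists of the pairs $(A,B)\in\Sp(U)\times\Sp(\Lambda)$ that agree on $M$. We write $x_U$ for the first coordinate of $x\in V$.

If $m\ge1$, an arc $s$ joining odd singularities $z,z'$ lifts to a closed curve $\hat s\in\Lambda^*$. The rule $\hat s\mapsto\{z,z'\}$ identifies the discriminant group $\Lambda^*/\Lambda$ with the even sets of odd singularities, modulo complementation. Mapping classes act on it through their permutations. If $m=0$, then $\Lambda=\ker\eps\subseteq H_1(X;\Z)$. In this case $\Lambda_0=\langle e,2f\rangle$, where $e\cdot f=1$, $\eps(f)=1$, and $e$ is dual to $\eps$ modulo two.

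\subsection{Invariant forms}
For an oriented simple closed curve $x\subseteq X_\circ$, let $\pi\eta(x)$ be its total turning angle relative to the horizontal foliation. Then $\eta\equiv\eps$ modulo two, and $\eta$ changes by $\pm k$ when $x$ crosses a singularity of order $k$.

In type III, $\rho=\eta+2 \bmod 4$ differs from twice the quadratic form of a spin structure \cite{Jo1} by a class in $H^1(X;\Z/4)$. It is therefore a function on $H_1(X;\Z)$ satisfying
\[
\rho(x+y)=\rho(x)+\rho(y)+2\,x\cdot y .
\]
On $V^+$, the function $q=\rho/2$ is a quadratic form modulo two, and $q(2f)=1$.

The translation structure on $p^{-1}(X_\circ)$ defines a $\tau$-invariant quadratic form $\varphi$ on its homology modulo two, equal to the index plus one on simple closed curves. It descends to $V$ exactly when no order is $2$ modulo $4$.

If $m=0$, choose a spin structure on $X$ with form $q_0$, and let $\hat q_0$ be the form of its pullback. Then $\mu(x)=\hat q_0(x)+q_0(x^+)$ does not depend on the choice; compare \cite{Mu}. Its polar form is $x\cdot\tau y$. It vanishes on lifts of simple closed curves with $\eps=0$, and equals $1$ on the preimage of a simple closed curve with $\eps=1$.

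The monodromy preserves all these forms. For $w\in U$ we have $(2w,0)=(1\pm\tau)\tilde w$. Hence, for $F=\varphi$ or $F=\mu$,
\begin{equation}\label{eq:shift}
F\bigl(x+(2w,0)\bigr)=F(x)+x_U\cdot w .
\end{equation}

\subsection{Transvections}\label{sec:transvections}
Let $L$ be a lattice with an alternating form. A tensor $u\otimes v$ acts by $x\mapsto(x\cdot u)v$. We write
\[
u^2=u\otimes u,\qquad u*w=u\otimes w+w\otimes u,\qquad T_u=1+u^2 .
\]
For nondegenerate $L$, let $\Sp^\sharp(L)$ and $\Sp_2^\sharp(L)$ be the groups of symplectic maps $1+Y$ with $Y\in L\otimes L$ and $Y\in2(L\otimes L)$, respectively. The first is the kernel of the action on $L^*/L$. A vector $v$ is \emph{unimodular} if $v\cdot L=\Z$.

A \emph{vanishing lattice} is a generating set $\Delta\subseteq L$ which is a single orbit of the group generated by the $T_\delta$, $\delta\in\Delta$, and which contains two vectors with product $1$. The form may be degenerate.

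\begin{fact}[Janssen {\cite[Section 2]{Ja}}]\label{fact:janssen}
A unimodular vector congruent modulo $2L$ to an element of a vanishing lattice $\Delta$ belongs to $\Delta$. If $L$ is nondegenerate, the group generated by the $T_\delta$ contains $\Sp_2^\sharp(L)$.
\end{fact}

Let $\Gamma(\ell)\subseteq\Sp(U)$ be the subgroup of level $\ell$, and let $S\subseteq M\otimes M$ be the space of symmetric tensors. The map $1+2Y\mapsto Y$ identifies $\Gamma(2)/\Gamma(4)$ with $S$, and similarly $\Gamma(4)/\Gamma(8)\cong S$. Let $S_1$ be spanned by all $u*w$, so that $S/S_1\cong M$. Let $S_0$ be spanned by those with $u\cdot w=0$. It is the kernel of the \emph{contraction} $u*w\mapsto u\cdot w$ on $S_1$. We define $N_0,N_1,N_2$ as the preimages of $S_0,S_1,S$ in $\Gamma(2)$.

Quadratic forms on $M$ are the linear forms on $S$, and $S_0$ is the common kernel of the quadratic refinements of the intersection form. For $h\ge2$ no refinement is $\Sp(M)$-invariant. Hence the only invariant subspaces containing $S_0$ are $S_0$, $S_1$ and $S$. A direct computation gives
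\begin{equation}\label{eq:perturb}
T_{u+2w}T_u^{-1}\equiv1+2\bigl(u*w+(u\cdot w)u^2\bigr)\pmod 4 .
\end{equation}

\section{Generating the level-two congruence subgroups}\label{sec:level}

A \emph{cylinder curve} is a curve in $X_\circ$ which becomes the core of a flat cylinder along some path in $\Q$. Shearing the cylinder shows that its Dehn twist lies in $\MRV$. The group $\MRV$ permutes the cylinder curves. Such a curve $c$ has $\eta(c)=0$. Either of its lifts defines classes $c^\pm$, up to sign, and the twist acts on $V^\pm$ as $T_{c^\pm}$. We also regard $c^-$ as an element of the degenerate lattice
\[
V_\circ^-=(1-\tau)H_1(p^{-1}(X_\circ);\Z).
\]

\begin{lem}\label{lem:stokes}
The classes of a nonseparating cylinder curve $c$ are unimodular. If $m=0$, no cylinder curve is dual to $\eps$ modulo two.
\end{lem}

\begin{proof}
Suppose that $\eps$ vanishes on $X_\circ\setminus c$. Cutting along $c$ then gives a translation surface with two boundary circles. Since $\eps\ne0$, they are glued by a half-turn, so they have the same nonzero period. This contradicts Stokes' theorem. The second claim follows. Moreover, some loop crossing $c$ once has $\eps=0$, and its classes have product $\pm1$ with $c^\pm$.
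\end{proof}

The next lemma is a standard construction; compare \cite{KZ,La}.

\begin{lem}\label{lem:one}
Every cylinder curve $c$ becomes, along some path in $\Q$, the core of a horizontal cylinder filling the surface.
\end{lem}

\begin{proof}
Make $c$ horizontal, and shear so that there is no vertical saddle connection. The vertical foliation is then minimal. Draw each vertical separatrix until it meets $c$. This cuts the surface into rectangles with horizontal sides on $c$ and one singularity on each vertical side. The lengths of the separatrices may be varied, provided that opposite sides of each rectangle remain equal. These linear conditions hold when all lengths are $1$, and then the surface is a single cylinder. Interpolate linearly.
\end{proof}

Consider such a surface, and call its horizontal saddle connections \emph{edges}. An edge is \emph{mixed} if it appears on both boundary circles of the cylinder. Otherwise it is a \emph{top} or a \emph{bottom} edge. The only condition on the lengths is that the top edges and the bottom edges have the same total length. Both kinds occur, because $\xi$ is not a square.

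A segment joining the two copies of a mixed edge $\gamma$ closes up to a cylinder curve $\theta_\gamma$ meeting $c$ once. It is defined up to twisting along $c$.

\begin{lem}\label{lem:triple}
Let $\alpha$ be a top edge and $\beta$ a bottom edge. There are cylinder curves $\theta,\theta'$, each crossing $\alpha$ and $\beta$ once and no other edge, such that:
\begin{enumerate}
\item $c^+\cdot\theta^+=c^+\cdot\theta'^+=0$, while $c^-\cdot\theta^-$ and $c^-\cdot\theta'^-$ equal $\pm2$;
\item $c^-+\theta^-+\theta'^-\in2V_\circ^-$, and $c^++\theta^++\theta'^+\equiv2f$ modulo $2V^+$ for a loop $f$ with $\eps(f)=1$;
\item for each mixed $\gamma$, some choice of $\theta_\gamma$ meets one of $\theta,\theta'$ once and is disjoint from the other.
\end{enumerate}
All these curves are cores of cylinders on a single surface.
\end{lem}

\begin{proof}
Give $\alpha$ and $\beta$ length close to $1$, and make the other edges very short. The surface is then close to the pillowcase obtained from $(\mathbb R/2\Z)\times[0,1]$ by folding both boundary circles, with the short edges at its corners. The closed geodesics of slopes $\infty$ and $1$ that stay away from the corners persist. These are $\theta$ and $\theta'$.

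The three curves lie in the four-holed sphere formed by the cylinder and the bands through $\alpha$ and $\beta$. Its double cover is a torus with four $\tau$-invariant holes, in which they lift to curves of slopes $0,\infty,1$. This gives (1) and the first half of (2). With suitable orientations, the three curves add up to twice a boundary component of the sphere, which gives the second half.

Finally, $\theta_\gamma$ is close to a segment from a bottom corner to a top corner. After twisting along $c$, this segment has slope $\infty$ or $1$, which gives (3).
\end{proof}

For $L\in\{V^+,V^-,V_\circ^-\}$, let $\Delta(L)$ be the set of classes of nonseparating cylinder curves.

\begin{prop}\label{prop:level}
If $g\ge1$, then $\Delta(L)$ is a vanishing lattice. In particular, $\RV^\pm$ contains $\Sp_2^\sharp(V^\pm)$.
\end{prop}

\begin{proof}
Take a one-cylinder surface with core $c$. The surface $X_\circ$ retracts onto the cylinder with one band attached for each edge. For a top or bottom edge $\alpha$, let $t_\alpha$ be a loop through its band which stays in the corresponding half of the cylinder. Modulo $c$, the two curves of Lemma \ref{lem:triple} are homologous to $t_\alpha\pm t_\beta$, up to sign and order.

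If $c$ separates, there is no mixed edge, so some $t_\alpha$ or $t_\beta$ is nonzero in $H_1(X)$. As they lie on different sides of $c$, the curve $\theta$ is then nonseparating. By Lemma \ref{lem:one}, we may therefore assume that $c$ is nonseparating. Fix a mixed edge $\gamma_0$. For each pair $\alpha,\beta$, let $\theta_{\alpha\beta}$ be the curve meeting a choice of $\theta_{\gamma_0}$ once, and let $\theta'_{\alpha\beta}$ be the other one.

Call a set of vectors \emph{connected} if any two are joined by a chain within it whose consecutive products are $\pm1$. The classes of $c$, the $\theta_\gamma$ and the $\theta_{\alpha\beta}$ form a connected set.

This set generates $V_\circ^-$, and hence $V^-$. Indeed, $p^{-1}(X_\circ)$ is homotopy equivalent to a graph with two vertices exchanged by $\tau$. Its loops are the lifts of $c$ and the $\theta_\gamma$. Its other edges are the lifts $\tilde t_\alpha,\tau\tilde t_\alpha$, where $\tilde t_\alpha$ starts at the first vertex. So $V_\circ^-$ is generated by $c^-$, the $\theta_\gamma^-$ and the classes $(1-\tau)(\tilde t_\alpha-\tilde t_\beta)$. The last equal $\pm\theta_{\alpha\beta}^-$ modulo $c^-$.

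The lattice $V^+$ is generated by $c$, the $\theta_\gamma$ and the classes $t_\alpha\pm t_\beta$. So, for a fixed pair $\alpha,\beta$, it is generated by $c$, the $\theta_\gamma$, the $\theta_{\alpha'\beta}$, the $\theta_{\alpha\beta'}$, and $\theta'_{\alpha\beta}$. The product of $\theta'_{\alpha\beta}$ with each of the other generators is $0$ or $\pm1$. For $c$ and $\theta_\gamma$ this is Lemma \ref{lem:triple}. For the rest it is $\pm t_\alpha\cdot t_{\alpha'}$ or $\pm t_\beta\cdot t_{\beta'}$. Thus $\theta'_{\alpha\beta}$ is either null-homologous or can be added to the connected set.

If $u\cdot v=\pm1$, then $T_uT_v(u)=\pm v$. So in each case the connected generating set lies in a vanishing lattice $\Delta_0\subseteq\Delta(L)$. Let $v\in\Delta(L)$. Choose $w\in L$ with $w\cdot v=1$, by Lemma \ref{lem:stokes}, and $\delta\in\Delta_0$ with $\delta\cdot v$ odd. The vector $\delta-(\delta\cdot v-1)w$ has product $1$ with $v$, and it lies in $\Delta_0$ by Fact \ref{fact:janssen}. Hence $\Delta(L)$ is a single orbit.
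\end{proof}

\section{Degenerations}\label{sec:degenerations}

We use three known facts. A \emph{base component} is a component of $\Q(4g-4)$ with $g\ge3$, of $\Q(9,-1)$, or of $\Q(5,-1)$.

\begin{fact}[\cite{La,Z2,CM}]\label{fact:base}
Every non-hyperelliptic component of genus at least two is a base component, or is obtained from one by breaking up its zero. The stratum $\Q(9,-1)$ is needed only for components with a single pole.
\end{fact}

The next two facts describe a stratum near its boundary. They follow from the plumbing construction of \cite{BCGGM,CMZ}; see also \cite{La}. No residue condition arises, because the limit differential is not a square.

\begin{fact}\label{fact:break}
Near a given non-square differential, breaking up a zero into singularities of prescribed orders gives a single component. Its monodromy group contains every order-preserving braid supported in a small disc around the zero. It also contains an extension over this disc of every monodromy element of the original component that fixes the zero.
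\end{fact}

\begin{fact}\label{fact:pinch}
Suppose that shrinking a closed saddle connection $f$ leads to a surface of genus $g-1$ with two new cone points, of angles $\kappa_1\pi$ and $\kappa_2\pi$, where both $\kappa_i$ are odd. Put $d=\gcd(\kappa_1,\kappa_2)$. Then the monodromy group contains $T_1^{\kappa_2/d}T_2^{\kappa_1/d}$, where $T_1,T_2$ are the twists along the curves parallel to $f$ on either side.
\end{fact}

The exponents arise because the plumbing parameters of the two nodes satisfy $t_1^{\kappa_1}=t_2^{\kappa_2}$. For the rest of this section, $\Q$ is not hyperelliptic.

\begin{lem}\label{lem:good}
If $g\ge2$, there are nonseparating cylinder curves $c,\theta,\theta',\theta_\gamma$ satisfying the conclusions of Lemma \ref{lem:triple}.
\end{lem}

\begin{proof}
By Gauss--Bonnet, the orders on each side of a separating cylinder add up to $2$ modulo $4$. This is impossible in a base component. Apply Lemma \ref{lem:triple} there. The four cylinders persist when the zero is broken up.
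\end{proof}

\begin{lem}\label{lem:torus}
If $g=1$, then $\MRV$ contains the twist along the boundary of every disc in $X$ whose boundary avoids $Z$.
\end{lem}

\begin{proof}
There are at least three poles, since the strata with two poles are hyperelliptic and $\Q(1,-1)$ is empty. Let $k=(k_1,\dots,k_n)$ be the orders. For $y\in X$ put
\[
F_y=\Bigl\{z\in X^n:\sum k_iz_i=y\Bigr\},
\]
and let $F_y^\circ$ be the complement of the diagonals in $F_y$. Then $F_0^\circ$ parametrizes, up to scale, the differentials on $X$ with labelled singularities. Solving for a pole identifies every $F_y$ with $X^{n-1}$.

Each diagonal cuts $F_y$ in a smooth connected divisor, since we can solve for a pole that it does not involve. These divisors are distinct, also for $y=0$. Otherwise a nonzero multiple of $k$ would be a sum of two differences of standard basis vectors. This is impossible, as $k$ has three negative entries.

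A general complete-intersection curve in $F_0$ meets the union of the diagonals transversally at smooth points. The same curve does so in $F_y$ for small $y$. By the Zariski--Lefschetz theorem, its punctured version carries the fundamental group of $F_y^\circ$. So the image of $\pi_1(F_0^\circ)$ in the pure braid group of $X$ contains that of $\pi_1(F_y^\circ)$.

The map $z\mapsto\sum k_iz_i$ is smooth and surjective, with connected fibres. By \cite[Lemma 1.5]{No}, for general $y$ the latter image is the kernel of the induced homomorphism to $\pi_1(X)$. This kernel contains the twists in question.
\end{proof}

\begin{lem}\label{lem:perm}
If $g\geq 1$, the monodromy group realizes every order-preserving permutation of $Z$.
\end{lem}

\begin{proof}
For $g=1$, this holds because $F_0^\circ$ is connected. For $g\ge2$, Fact \ref{fact:break} gives all permutations fixing the pole of the base component, if there is one. The monodromy group is transitive on the poles, by Boissy's theorem that a Rauzy class is determined by its component and the order of its root \cite{Bo}. Together these give all permutations.
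\end{proof}

\begin{lem}\label{lem:odd}
Suppose that $m=0$ and that some order $k$ has smaller $2$-adic valuation than $4g-4$. Then the image of $\MRV$ in $\Mod(X)$ contains $T_f^j$, where $f$ is a simple closed curve with $\eps(f)=1$, and $j$ has the same valuation as $k$.
\end{lem}

\begin{proof}
Put $k'=4g-4-k$, which has the same valuation as $k$. By Facts \ref{fact:base} and \ref{fact:break}, it suffices to treat the component of $\Q(k,k')$ obtained from a given component of $\Q(4g-4)$. We may assume that $k\le k'$. Take a one-cylinder surface in the latter component. Its edges are loops. Call an edge \emph{odd} if $\eps$ is $1$ on it.

We claim that some odd edge $f$ is neither the only top edge nor the only bottom edge. The sum $\eps^*$ of all top and bottom edges is dual to $\eps$ modulo two. Since $\eps^*\cdot\eps^*=0$, an even number of these edges are odd. So if the claim fails, either no edge is odd, or the odd edges are the only top edge $\alpha$ and the only bottom edge $\beta$. A class modulo two that meets every edge evenly is $0$ or $c$. Hence $\eps^*=c$ in the first case, and $\eps^*\in\{\theta,\theta+c\}=\{\theta,\theta'\}$ in the second. Both contradict Lemma \ref{lem:stokes}.

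There are $4g-2$ half-edges around the zero. As $f$ is odd, its two ends are at an even cyclic distance $r$, so $r\le2g-2\le k'$. Choose $k'+1$ consecutive half-edges containing both ends, and separate them from the others by a new short edge. This gives a surface in our component of $\Q(k,k')$, on which $f$ is a loop at the zero of order $k'$.

By the claim, $f$ can be shrunk while the other lengths stay bounded below. The new cone angles are $(r-1)\pi$ and $(k'+1-r)\pi$. Fact \ref{fact:pinch} gives $T_f^{k'/d}$ with $d$ odd.
\end{proof}

\section{The plus and minus groups}\label{sec:plusminus}

Until Proposition \ref{prop:hyp}, the component is non-hyperelliptic and $g\ge1$. A bar denotes reduction modulo two.

\begin{lem}\label{lem:all}
For $L\in\{V^+,V^-,V_\circ^-\}$, the set $\Delta(L)$ consists of all unimodular vectors, with one exception: in type III, $\Delta(V^+)$ consists of those with $q=1$.
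\end{lem}

\begin{proof}
By Fact \ref{fact:janssen}, it suffices to find $\bar\Delta\subseteq\bar L$. Let $K$ be the radical of $\bar L$, so that $\bar L/K=M$.

The cylinder twists act irreducibly on $M$, since $\bar\Delta$ is a single orbit and spans. By McLaughlin's theorem \cite{McL}, an irreducible subgroup of $\Sp(M)$ generated by transvections is $\Sp(M)$, an orthogonal group, or a symmetric group on $2h+1$ or $2h+2$ letters. For $h=1$ it is $\Sp(M)$. For $h\ge2$, Lemma \ref{lem:good} gives three transvections along the nonzero vectors of an isotropic plane. An orthogonal group contains no such triple. Among the symmetric groups only $\mathfrak S_6=\Sp(4,\Z/2)$ does. So the twists generate $\Sp(M)$, and $\bar\Delta$ maps onto $M\setminus\{0\}$.

Suppose that $\delta,\delta+e,\delta'\in\bar\Delta$, with $e\in K$ and $\delta\cdot\delta'=1$. Then $\delta'+e=T_\delta T_{\delta+e}(\delta')\in\bar\Delta$. Hence $K'=\{e\in K:\delta+e\in\bar\Delta\}$ does not depend on $\delta$, and it is a subgroup. Modulo $K'$, the set $\bar\Delta$ is therefore the image of a section $s\colon M\setminus\{0\}\to\bar L/K'$.

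We have $s(x)+s(y)+s(x+y)=0$ when $x\cdot y=1$. For distinct orthogonal $x,y$, this sum is a constant $e_0\in K/K'$, because $\Sp(M)$ is transitive on such pairs and the twists fix $K$. Put $e_0=0$ if $h=1$. For any quadratic refinement $q_0$ on $M$, the map
\[
x\mapsto s(x)+(q_0(x)+1)e_0,\qquad 0\mapsto0,
\]
is then linear. Since $\bar\Delta$ spans, $K/K'$ is generated by $e_0$. So there are two possibilities. If $e_0=0$, then $\bar\Delta=\bar L\setminus K$. Otherwise, $\bar\Delta$ is the set of vectors outside $K$ on which some quadratic refinement $q'$ equals $1$, and $q'(e_0)=1$.

By Lemmas \ref{lem:triple}(2) and \ref{lem:good}, $e_0=0$ on the minus side, and also on the plus side in type I. On the plus side in types II and III, $e_0$ is the class of $2f$. In type III, $q=1$ on $\bar\Delta$ and $q(2f)=1$, so the second possibility holds with $q'=q$. In type II, Lemma \ref{lem:odd} gives $T_f^j$ with $j\equiv2$ modulo $4$. It preserves $\bar\Delta$ and maps $e$ to $e+2f$ in $\bar L$. It cannot preserve $q'$, so the first possibility holds.
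\end{proof}

In particular, $\RV$ projects onto $\Sp(U)$. Let $G$ be its projection to $\Sp(\Lambda)$.

\begin{lem}\label{lem:sharp}
In types I and II, $G$ contains $\Sp^\sharp(\Lambda)$. In type III, the stabilizer of $\rho$ equals $G\cup G\,T_{2f}$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:level}, we may work modulo $\Sp_2^\sharp(\Lambda)$, that is, with maps $1+Y$ where $Y\in\bar\Lambda\otimes\bar\Lambda$. Keep the notation $K,K'$ of the previous proof.

In type III, $K$ has four elements and $q$ is linear on it. We may take $e$ to be the nonzero element of $K'=\ker q|_K$. The stabilizer of $\rho$ fixes $e$, and it fixes $2f$ as $q(2f)=1$ and it preserves $H_1(X;\Z)$. It therefore lies in $\Sp^\sharp(\Lambda)$.

Let $B=1+Y$ lie in $\Sp^\sharp(\Lambda)$, and assume in type III that it preserves $\rho$. After multiplying by cylinder twists, $B$ acts trivially on $M$. For $Y=\sum u_i\otimes v_i$, being symplectic means that
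\[
\sum(u_i\otimes v_i-v_i\otimes u_i)=\sum(v_i\cdot v_j)\,u_i\otimes u_j .
\]
Modulo two, the right side now lies in $K\otimes K$. So $Y\equiv\sum x_i*e_i$ modulo $K\otimes K$, where the $x_i\in\bar\Delta$ are independent in $M$ and $e_i\in K$. In type III, $e_i\in K'$ because $B$ preserves $q$. For $x\in\bar\Delta$ and $e'\in K'$, the group $G$ contains
\begin{equation}\label{eq:P}
T_{x+e'}T_x^{-1}\equiv1+x*e'+e'^2 .
\end{equation}
Multiplying by such elements, we may assume that $Y\in K\otimes K$. Then $Y$ is symmetric, so $B$ is a product of transvections along vectors of $K$.

If $h=1$, the twist around an arc $s$ joining two odd singularities acts on $\Lambda$ as $T_{2\hat s}$. These twists lie in $G$ by Lemma \ref{lem:torus}. The tensors $(2\hat s)^2$ span the symmetric tensors of $K$, so $B\in G$.

Let $h\ge2$. Take $x_1,x_2,x_3\in\bar\Delta$ above the nonzero vectors of an isotropic plane, with sum $e_1\in K$. The product of the three elements \eqref{eq:P} is
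\[
1+e_1*e'+e'^2\equiv T_{e_1}T_{e_1+e'} .
\]
In types I and II we can arrange $e_1=0$, so $B\in G$. In type III we can arrange $e_1=2f$, so $T_{2f}T_{2f+e}\in G$. There, $T_{2f}$ and $T_{2f+e}$ preserve $\rho$, while $T_e$ does not, since $\rho(f+e)=\rho(f)+2$. Hence $B$ lies in the group of order four generated by $T_{2f}$ and $T_{2f+e}$.
\end{proof}

\begin{prop}\label{prop:nonhyp}
Theorem \ref{thm:main} holds for non-hyperelliptic components of positive genus.
\end{prop}

\begin{proof}
It remains to identify $G$, which is contained in the stated group by Section \ref{sec:prelim}. In type I, equality follows from Lemmas \ref{lem:sharp} and \ref{lem:perm}.

In type II, the stabilizer of $\eps$ acts on $\Lambda^*/\Lambda\cong(\Z/2)^2$ fixing the class of $f$, hence through a group of order at most two. The element $T_f^j$ of Lemma \ref{lem:odd}, with $j\equiv2$ modulo $4$, acts nontrivially.

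In type III we must decide whether $T_{2f}\in G$. If $h\ge3$, choose $x_i\in\{a_i,a_i+2f\}$ with $q(x_i)=0$, for $i=1,2,3$. The seven vectors $2f+\sum_{i\in I}x_i$, with $I\ne\emptyset$, lie in $\Delta(\Lambda)$. The product of their transvections is congruent to $T_{2f}$.

If $h=2$, the stratum is $\Q(4,4)$ or $\Q(8)$. For $\Q(4,4)$, Lemma \ref{lem:odd} gives an odd power of $T_f^4=T_{2f}$. For $\Q(8)$, we show in the Appendix that $T_{2f}\notin G$.
\end{proof}

A surface in a hyperelliptic component is a double cover of a sphere carrying a set $P$ of simple poles and two further points $y_1,y_2$ \cite{La}. It is branched over $P$ and over those $y_i$ whose order is even, possibly zero. Put $C^+=X$. Let $C^-$ be the double cover branched over $P$ and over those $y_i$ of odd order. The third double cover of the sphere lying under $\hat X$ is branched over $y_1,y_2$ only. Hence $V^\pm$ and $H_1(C^\pm;\Z)$ span the same rational space.

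\begin{prop}\label{prop:hyp}
For a hyperelliptic component, $\RV^\pm$ consists of the elements of $\Sp(H_1(C^\pm;\Z))$ whose reduction modulo two is induced by a permutation of $P$. In genus zero, Theorem \ref{thm:main}(I) holds.
\end{prop}

\begin{proof}
In genus zero the singularities move freely, so the monodromy group consists of all order-preserving mapping classes. For a hyperelliptic component, $\MRV$ therefore consists of the root-fixing lifts of the mapping classes of the sphere that preserve $P$ and fix $y_1,y_2$.

By A'Campo's theorem \cite{AC}, the full twists around arcs joining branch points of a double cover of the sphere generate the level-two subgroup of its symplectic group. Their lifts supported near the preimages of the arcs fix the root of $C^+$. On the minus side the choice of lift does not matter, since $\tau\in\RV$. Half-twists supply the permutations, which proves both statements.
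\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{The action on the double cover}\label{sec:joint}

\begin{prop}\label{prop:finite}
For every component, $\RV$ has finite index in the centralizer of $\tau$.
\end{prop}

\begin{proof}
We may assume that $g\ge1$. Take $c,\theta,\theta',\theta_\gamma$ as in Lemma \ref{lem:triple}, with $\theta_\gamma$ meeting $\theta$ once. Let $y$ be the image of $\theta$ under the $\pm2$nd power of the twist along $\theta_\gamma$. For a suitable sign, $c^-\cdot y^-=0$ and $c^+\cdot y^+=\pm2$.

The commutator of the twists along $c$ and $\theta$ is trivial on $V^+$ and has infinite order on $V^-$. For $c$ and $y$ the roles are reversed. So the kernels of the two projections of $\RV$ are infinite normal subgroups of $\RV^-$ and $\RV^+$, and the two quotients are isomorphic. If one of $V^\pm$ has rank at least four, this common quotient is finite by Margulis' normal subgroup theorem \cite{Ma}.

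The only other case is $\Q(2,-1,-1)$. There $\theta'^+=0$ and $\theta'^-=\pm2\theta_\gamma^-$. So the kernel in $\RV^-=\mathrm{SL}(2,\Z)$ contains the fourth power of a primitive transvection, whose normal closure is the level-four subgroup.
\end{proof}

From now on, the component is non-hyperelliptic and $g\ge1$. Then $N\subseteq\Gamma(2)$ is normal in $\Sp(U)$. Let $S_N\subseteq S$ be its image. By \eqref{eq:shift}, $N\subseteq N_1$ whenever $\varphi$ or $\mu$ is defined on $V$.

\begin{lem}\label{lem:normal}
Let $h\ge2$. Then $S_N\supseteq S_0$. If $h\ge3$ or $S_N\ne S_0$, then $N\supseteq\Gamma(4)$.
\end{lem}

\begin{proof}
Apply the previous proof to the curves of Lemma \ref{lem:good}. We obtain $n=[T_x,T_y]\in N$, where $x,y\in U$ satisfy $x\cdot y=2$ and are independent modulo two. They span a primitive sublattice, so some $b$ has $x\cdot b=1$ and $y\cdot b=0$. In a suitable symplectic basis, therefore, $x=a_1$ and $y=2b_1+ra_2$ with $r$ odd.

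By \eqref{eq:perturb}, $n=T_{y-2x}T_y^{-1}$ has image $a_1*a_2$ in $S$. Hence $S_N\supseteq S_0$. Likewise, using $n^2$, the image of $N\cap\Gamma(4)$ in $\Gamma(4)/\Gamma(8)$ contains $S_0$.

For $w\in u^\perp$, put $E(u,w)=1+u*w$. Then
\begin{equation}\label{eq:eichler}
E(u,w)E(u,w')=E(u,w+w')\,T_u^{\,w'\cdot w}.
\end{equation}
Suppose that $n$ fixes $u$, and let $w,w'\in u^\perp$. Taking the commutator of $n$ with $E(u,w)$, and then with $E(u,w')$, shows that $T_u^{2(nw-w)\cdot w'}\in N$. Now $nb_1-b_1=2(y-2x)$. The choice $u=a_2$ and $w=w'=b_1$ gives $T_u^8\in N$. If $h\ge3$, the choice $u=a_3$, $w=b_1$ and $(y-2x)\cdot w'=1$ gives $T_u^4\in N$. For $h\ge2$, the normal closure of $T_u^\ell$ is $\Gamma(\ell)$ \cite{Me}. So $N\supseteq\Gamma(8)$, and $N\supseteq\Gamma(4)$ if $h\ge3$.

Suppose finally that $S_N\supseteq S_1$ but $N\not\supseteq\Gamma(4)$. Then $N\cap\Gamma(4)$ lies in the preimage $H\subseteq\Gamma(4)$ of $S_1$. Let $\sigma$ act as $-1$ on $\langle a_1,b_1\rangle$ and trivially on its orthogonal complement. Its image in $S$ is $a_1*b_1$, so $\sigma k\in N$ for some $k\in\Gamma(4)$. The class of $k$ in $\Gamma(4)/H\cong M$ is unique. It is thus fixed by the centralizer of $\sigma$, and so it is zero.

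Hence the normal subgroup $NH$ contains $\sigma$. It then contains $[\sigma,T_{a_1+a_2}]=E(a_1,-2a_2)$, and the conjugates $E(a_1,2w)$ for $w=a_2$, $b_2$ and $a_2+b_2$. By \eqref{eq:eichler}, it contains $T_{a_1}^4$. This contradicts $NH\cap\Gamma(4)=H$.
\end{proof}

\begin{lem}\label{lem:genusone}
If $g=1$, then $N\supseteq N_1=\pm\Gamma(4)$.
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:torus} to two discs. The first contains all odd singularities and has $\eps\ne0$ on its complement. Its boundary lifts to the class $\pm(1-\tau)v$, where $v$ lifts a nonseparating curve of the complement with $\eps=0$. So its twist acts as $(1,T_{v^-}^4)$. The vector $v^-$ is unimodular, so by Lemma \ref{lem:all} some cylinder twist acts as $(T_u,T_{v^-})$. Hence $T_u^4\in N$, and $N\supseteq\Gamma(4)$.

The second disc is disjoint from $c$ and $\theta_\gamma$, and contains all odd singularities but one. Its twist has a lift acting as $-1$ on $V_0$, and trivially on the summand $\Z[\tau]^2$ spanned by the lifts of $c$ and $\theta_\gamma$. The element $(T_cT_{\theta_\gamma})^3$ does the opposite. So $-1\in\RV$, and $-\tau=(-1,1)$ shows that $-1\in N$.
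\end{proof}

\begin{lem}\label{lem:nonspin}
In type I, if some order is $2$ modulo $4$, then $S_N\not\subseteq S_1$.
\end{lem}

\begin{proof}
Let $\ell$ be a loop around a preimage of a zero of such an order, so that $\varphi(\ell)=1$. By Lemma \ref{lem:all}, there are lifts $\delta,\delta'$ of nonseparating cylinder curves with $\delta'^-=\delta^-+\ell^-$ in $V_\circ^-$. Then $\delta'-\delta-\ell$ is $\tau$-invariant, so it is the transfer $p^*w$ of some $w\in H_1(X_\circ;\Z)$.

The form $\varphi$ is additive on transfers. It vanishes on the transfers of classes with $\eps=0$ and of loops around odd singularities, hence on all transfers. From $\varphi(\delta)=\varphi(\delta')=1$ we deduce that $\delta^+\cdot w$ is odd.

In the closed surface, $\delta'^-=\delta^-$ and $\delta'^+=\delta^++2w$. So the quotient of the two twists lies in $N$. By \eqref{eq:perturb}, its image is not in $S_1$.
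\end{proof}

In the remaining cases, let $F=\varphi+1$ in type I and $F=\mu$ in types II and III. Thus $F$ vanishes on lifts of cylinder curves.

\begin{lem}\label{lem:cube}
Let $\lambda_I=\lambda_\emptyset+\sum_{i\in I}x_i$, for $I\subseteq\{1,2,3\}$, be vectors in the span of $a_1,\dots,a_h$ and one vector of $\Lambda_0$. Let $j$ be odd. Suppose that each $\lambda_I$ either lies in $\Delta(\Lambda)$ or is \emph{special}, meaning that $\lambda_I\in\Lambda_0$ and $(1,T_{\lambda_I}^j)\in\RV$. If the sum of $F(\tilde\lambda_I)$ over the special vectors is $1$, then $S_N\not\subseteq S_0$.
\end{lem}

\begin{proof}
Let $u_I$ be the $U$-component of $\lambda_I$. If $\lambda_I$ is not special, some cylinder curve has a lift $\tilde\lambda_I+(2w_I,0)$. By \eqref{eq:shift}, $u_I\cdot w_I=F(\tilde\lambda_I)$.

Multiply the powers with exponent $(-1)^{|I|}j$ of these twists and of the elements $(1,T_{\lambda_I})$ for special $\lambda_I$. The $\lambda_I$ are pairwise orthogonal and $\sum(-1)^{|I|}\lambda_I^2=0$. So the product is trivial on $\Lambda$, and lies in $N$. The same identity holds for the $u_I$. By \eqref{eq:perturb}, the image $Y\in S$ of the product is therefore a sum in which each non-special $I$ contributes an odd number of conjugates of
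\[
u_I*w_I+(u_I\cdot w_I)u_I^2 .
\]
The conjugating elements fix all the $a_i$.

Let $q_0$ be a refinement vanishing on the span of the $a_i$. It takes the value $u_I\cdot w_I$ on each of these conjugates. So $q_0(Y)$ is the sum of $F(\tilde\lambda_I)$ over the non-special $I$. Since $F$ is affine on the cube of the $\tilde\lambda_I$, its sum over all eight vertices is zero. Hence $q_0(Y)=1$.
\end{proof}

\begin{lem}\label{lem:eight}
If all orders are divisible by $8$, then $N\subseteq N_0$.
\end{lem}

\begin{proof}
Here $h$ is even, and $\eta$ modulo $8$ is an isotopy invariant of curves on the closed surface, preserved by the monodromy. An element of $N$ lifts a mapping class in the Torelli group of $X$. By Johnson's theorem \cite{Jo2}, this class is a product of maps $T_\gamma T_{\gamma'}^{-1}$, where $\gamma$ and $\gamma'$ cobound a subsurface of genus one.

By Poincar\'e--Hopf, $\eta(\gamma)-\eta(\gamma')\equiv4$ modulo $8$. So such a map changes $\eta(x)$ by $4\,x\cdot\gamma$. As the product preserves $\eta$, the curves $\gamma$ add up to zero in $H_1(X;\Z/2)$.

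It now suffices to show that each lift of $T_\gamma T_{\gamma'}^{-1}$ acts on $U$ as an element of $N_1$ with contraction $\eps(\gamma)$. The choice of lift does not matter, since $-1$ has contraction $h\equiv0$. If $\eps(\gamma)=0$, the classes $\gamma^-$ and $\gamma'^-$ are orthogonal and congruent modulo two, and we apply \eqref{eq:perturb}. If $\eps(\gamma)=1$, one lift is $\tau$ above the subsurface and the identity above its complement. It acts on $U$ as a conjugate of $\sigma$, which has contraction $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:joint}]
Finite index is Proposition \ref{prop:finite}. Genus one follows from Lemmas \ref{lem:genusone} and \ref{lem:nonspin}, together with the inclusion $N\subseteq N_1$ when $\varphi$ is defined.

Let $h\ge2$. By Lemma \ref{lem:normal}, it suffices to determine $S_N$. Lemma \ref{lem:nonspin} gives the case $N=N_2$. Lemma \ref{lem:eight} gives the case $N=N_0$, in which $h\ge4$ because $\Q(8)$ is excluded. In all other cases $S_N\subseteq S_1$, and we must show that $S_N\ne S_0$. We use Lemma \ref{lem:cube}, with $\lambda_\emptyset=0$ unless stated otherwise. The non-special vertices lie in $\Delta(\Lambda)$ by Lemma \ref{lem:all}.

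\emph{Type I, $m=1$.} As $\Q(5,-1)$ and $\Q(4,1,-1)$ are excluded and $\Q(3,1)$ is empty, $h\ge3$. Take $x_i=a_i$. The only special vertex is $0$, and $F(0)=1$.

\emph{Type I, $m\ge2$.} The disc of Fact \ref{fact:break} contains at least three odd singularities. Two of them have orders $k\equiv k'$ modulo $4$. Join them by an arc $s$ in that disc. The twist around $s$ acts as $(1,T_{2\hat s})$, and $\varphi(\hat s)\equiv(k+k')/2\equiv1$. Choose the splitting so that $\hat s\in V_0$, and take $(x_1,x_2,x_3)=(a_1,a_2,2\hat s)$. The special vertices contribute $F(0)+F(\hat s)=1$.

\emph{Type II.} The square of the element of Lemma \ref{lem:odd} is an odd power of $T_f^4=T_{2f}$. It lifts to a power of the twist along $p^{-1}(f)$, which is trivial on $V^-$. So $2f$ is special. Take $(x_1,x_2,x_3)=(a_1,a_2,2f)$, and recall that $\mu(p^{-1}(f))=1$.

\emph{Type III.} If $h$ is odd, then $\tau\in N$ has contraction $1$. If $h$ is even, then $h\ge4$, since $\Q(8)$ and $\Q(4,4)$ are excluded. Some order is $4$ modulo $8$, so Lemma \ref{lem:odd} again makes $2f$ special. Take $\lambda_\emptyset=2f$, and $x_i\in\{a_i,a_i+2f\}$ with $q(x_i)=0$.
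\end{proof}

We can now state the full classification.

\begin{thm}\label{thm:classification}
Let $\Q$ be a non-hyperelliptic component of positive genus, other than $\Q(5,-1)$, $\Q(4,1,-1)$, $\Q(8)$ and $\Q(4,4)$. Then $\RV$ consists of all elements of $\Sp(V)$ that commute with $\tau$, act on $V^\pm$ as elements of the groups in Theorem \ref{thm:main}, and:
\begin{itemize}
\item preserve $\varphi$, if some order is odd and none is $2$ modulo $4$;
\item preserve $\mu$, if all orders are even;
\item are induced by a mapping class preserving $\eta$ modulo $8$, if all orders are divisible by $8$.
\end{itemize}
\end{thm}

\begin{proof}
These conditions define a group containing $\RV$ and having the same projection to $\Sp(\Lambda)$. By \eqref{eq:shift} and the proof of Lemma \ref{lem:eight}, the kernel of this projection is contained in the group $N$ found in Theorem \ref{thm:joint}.
\end{proof}

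Corollary \ref{cor:monodromy} follows as well. The monodromy group contains $\RV$ and realizes the permutations of Lemma \ref{lem:perm}. None of the other upper bounds for non-hyperelliptic components uses the root.

\section*{Appendix}

We show that $T_{2f}\notin\RV^+$ for $\Q(8)$.

By the proof of Lemma \ref{lem:sharp}, the stabilizer of $\rho$ is generated, modulo $\Sp_2^\sharp(\Lambda)$, by transvections $T_v$ with $q(v)=1$. Embed $(\bar\Lambda,q)$ in a nondegenerate quadratic space. The maps $1+Y$ act on this space, and these generators act as reflections. So the Dickson invariant gives a character with value $1$ on each generator. Let $\chi$ be its sum with the sign character of $\Sp(M)\cong\mathfrak S_6$. Then $\chi$ vanishes on $\Sp_2^\sharp(\Lambda)$ and on cylinder twists, while $\chi(T_{2f})=1$. We prove that $\chi$ vanishes on the monodromy.

If $X$ is a plane quartic, then $\xi$ is cut out by a conic meeting $X$ in one point. This conic is smooth. Otherwise it would consist of two lines tangent to $X$ at that point, and $\xi$ would be a square. Take the conic to be $y=x^2$ and the point to be the origin. Then $X$ has equation
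\[
y^4+(y-x^2)R(x,y)=0,\qquad \deg R\le2 .
\]
Let $\mathcal R\subseteq\mathbb C^6$ be the set of $R$ giving smooth quartics. The stabilizer of the conic and the point in $\mathrm{PGL}(3,\mathbb C)$ is connected and two-dimensional. The quotient of $\mathcal R$ by it is a nonempty Zariski-open subset of $\Q(8)/\mathbb C^*$, which is connected \cite{La}. Hence $\pi_1(\mathcal R)$ surjects onto the monodromy group. It is generated by meridians of the components of the complement of $\mathcal R$.

The quartic meets the conic only at the origin, and it is singular there exactly when $R(0,0)=0$. At a point off the conic, the $2$-jet of the equation can be prescribed freely. So the quartics that are singular off the conic form an irreducible hypersurface, whose general member has only nodes, all off the conic. The differential has double poles at these nodes. The vanishing cycles are thus cylinder curves, and $\chi$ vanishes on this meridian.

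For the other component, write $R=t+rx+\cdots$ with $r\ne0$ and $t$ small. Near the origin, $u=y-x^2$ and $v=R$ are coordinates, and the equation reads $uv+y^4=0$. At $u=v=0$ we have $x\sim-t/r$ and $y=x^2$. So the critical value is asymptotic to $(t/r)^8$. The meridian therefore acts on $H_1(X;\Z)$ as $T_w^8=T_{2w}^2$, where $w$ is the vanishing cycle. This element lies in $\Sp_2^\sharp(\Lambda)$, so $\chi$ vanishes on it too. Hence $\RV^+=\ker\chi$. \qed

\end{document}
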